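# Global solutions of cubic quasilinear dispersive and wave equations with small Sobolev data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ifrim and Tataru conjectured that, in two or more space dimensions, cubic quasilinear dispersive flows have global scattering solutions for all small Sobolev data, with no localization. We prove this for general dispersion relations, at sufficiently high regularity. For first-order nonlinearities, the only dispersive assumption is $t^{-1}$ decay of the linear flow. The method also gives global solutions for cubic quasilinear wave systems in three dimensions, at the classical regularity $s>5/2$, and for quadratic quasilinear Klein–Gordon equations in two dimensions. For both problems only almost global existence was known. The main new step converts the logarithmic failure of the endpoint Strichartz estimate into a loss of $O(\epsilon^2)$ derivatives, uniformly in time. We show that this loss can occur.

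## 1. Introduction

### 1.1. Previous results

The following conjecture was posed in [IT] and is Conjecture 3 of Ifrim, Pineau and Tataru [IPT1].

> Cubic quasilinear dispersive flows with small data give rise to global in time, scattering solutions in two and higher dimension.

Smallness is measured in unweighted Sobolev spaces, and scattering may take place in a weaker topology.

Progress has been made one equation at a time. The conjecture was proved for elliptic Schrödinger flows in [IT] and for ultrahyperbolic ones in [IPT1]. Global solutions were then constructed for gravity water waves [IPT2]. For the skew mean curvature flow in dimensions $d\ge3$, see [SZZ]. These results hold at low regularity. As noted in [IPT2], general dispersion relations had been treated only for the one-dimensional version of the conjecture.

The standard energy method needs the endpoint $L^2_tL^\infty_x$ Strichartz estimate. This estimate is false for two-dimensional Schrödinger and three-dimensional wave equations [MS, KM]. Its logarithmic substitute gives only exponentially long lifespans, as in Zheng's work on water waves [Zh]. For two classical equations this remained the best known result.

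* **Cubic quasilinear wave systems in $\mathbb R^{1+3}$.** For data of size $\epsilon$ in $H^{s+1}\times H^s$, with $s\ge4$ an integer, Gao, Li and Yin [GLY] obtain the lifespan $e^{c/\epsilon^2}$. This becomes $e^{c/\epsilon}$ if the nonlinearity depends on the undifferentiated unknown. They state global existence for $s>5/2$ as an open problem.
* **Quadratic quasilinear Klein–Gordon equations in $\mathbb R^{1+2}$.** Hou and Yin [HY] obtain the lifespan $e^{c/\epsilon^2}$.

Both papers prove global existence when the data are also small with a spatial weight $\langle x\rangle^\mu$, $\mu>0$.

### 1.2. New results

Let $d\ge2$ and $m\ge1$. Write $S^l$ for the symbols satisfying $|\partial^\alpha\sigma(\xi)|\lesssim\langle\xi\rangle^{l-|\alpha|}$. For $u:\mathbb R^{1+d}\to\mathbb C^n$ consider

$$
i\partial_tu=\Lambda(D)u+N(u),\qquad N(u)=\sum_\ell a_\ell(Ju)\,\sigma_\ell(D)u+F(Ju).\tag{1}
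$$

The sum is finite, and we assume the following.

* $\Lambda(\xi)$ is Hermitian, measurable and polynomially bounded.
* Each $\sigma_\ell\in S^m$ is Hermitian, and $J$ is a Fourier multiplier with rectangular matrix symbol in $S^{m-1}$.
* $a_\ell$ and $F$ are smooth in the real sense, $a_\ell(z)=O(|z|^2)$ is a real scalar, and $F(z)=O(|z|^3)$.

No phase rotation symmetry, conservation law or null condition is assumed. With $P_{\le k}$ the smooth projection to frequencies $\lesssim 2^k$, *dispersive* means that for some $\kappa\ge0$

$$
\|e^{-it\Lambda(D)}P_{\le k}\|_{L^1\to L^\infty}\lesssim 4^{\kappa k}|t|^{-1},\qquad k\ge0.\tag{D}
$$

By stationary phase, (D) holds for every smooth scalar symbol whose Hessian has at least two eigenvalues of modulus $\gtrsim\langle\xi\rangle^{-C}$, of any signs. It holds with $\kappa=1$ for $|\xi|$ in $\mathbb R^3$ and for $\langle\xi\rangle$ in $\mathbb R^2$.

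When $m>1$, even the local theory relies on local smoothing. In that case we add the usual principal type condition.

**(P)** The matrices $\Lambda$ and $\sigma_\ell$ are diagonal. Each entry $\omega$ of $\Lambda$ is $C^1$, and $\nabla\omega$ is locally the Fourier transform of an integrable function. For large $|\xi|$, $\omega$ agrees with a symbol in $S^m$ and $|\nabla\omega|\gtrsim|\xi|^{m-1}$.

The last inequality is automatic if $\omega$ is homogeneous of degree $m>1$ with nondegenerate Hessian.

**Theorem 1.** *Assume (D), and let $\|u(0)\|_{H^s}\le\epsilon$ with $\epsilon$ sufficiently small.*

*(a) Let $m=1$ and $s>\max(\frac d2+1,\kappa+\frac32)$. Then (1) has a unique solution $u\in C(\mathbb R;H^s)$. It satisfies*

$$
\|u(t)\|_{H^{s-C\epsilon^2}}\le C\epsilon,\qquad \|u(t)\|_{H^s}\le C\epsilon\langle t\rangle^{C\epsilon^2},\tag{2}
$$

*and $e^{it\Lambda(D)}u(t)$ converges in $H^{s-C\epsilon^2}$ as $t\to\pm\infty$.*

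*(b) Let $m>1$, assume (P), and let $s$ be a sufficiently large integer. Then (1) has a unique solution $u\in C(\mathbb R;H^s)$. It satisfies $\|u(t)\|_{H^s}\le C\epsilon$ and scatters in $H^s$.*

Next consider real wave systems on $\mathbb R^{1+3}$ with speeds $\mathsf c_I>0$, where $\partial=(\partial_t,\nabla)$:

$$
(\partial_t^2-\mathsf c_I^2\Delta)\phi^I=\sum_{\alpha,\beta,J}Q^{\alpha\beta}_{IJ}(\phi,\partial\phi)\,\partial_\alpha\partial_\beta\phi^J+F^I(\phi,\partial\phi).\tag{3}
$$

The smooth functions $Q^{\alpha\beta}_{IJ}=Q^{\beta\alpha}_{IJ}=Q^{\alpha\beta}_{JI}$ and $F^I$ vanish at the origin to second and third order, respectively.

**Theorem 2.** *Let $s>5/2$ and $\|\phi(0)\|_{H^{s+1}}+\|\phi_t(0)\|_{H^s}\le\epsilon$, with $\epsilon$ sufficiently small. If $Q$ or $F$ depends on $\phi$ itself, assume also $\|\phi_t(0)\|_{\dot H^{-1/2}}\le\epsilon$. Then (3) has a unique solution with $(\phi,\phi_t)\in C(\mathbb R;H^{s+1}\times H^s)$. The gradient $\partial\phi$ satisfies (2) and scatters in $H^{s-C\epsilon^2}$.*

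This covers timelike minimal hypersurfaces near a hyperplane, and the Skyrme and Faddeev models near a constant map, without symmetry assumptions.

**Theorem 3.** *On $\mathbb R^{1+2}$ consider the real scalar equation*

$$
\phi_{tt}-\Delta\phi+\phi=G(\phi,\partial\phi,\partial^2\phi),
$$

*where $G$ is smooth, affine in $\partial^2\phi$, and vanishes to second order at the origin. Let $s$ be a sufficiently large integer. Data of sufficiently small size $\epsilon$ in $H^{s+1}\times H^s$ give a unique global solution in that space. The function $u=\phi_t-i\langle D\rangle\phi$ stays of size $O(\epsilon)$ in $H^{s-C\epsilon^2}$ and scatters there.*

**Theorem 4.** *(a) The loss in Theorem 1(a) is sharp up to the constant. There is a system (1) with $d=2$, $m=\kappa=1$ and nondegenerate Hessians such that, for every $s>5/2$, some $c>0$ and all small $\epsilon$,*

$$
\sup\{\|u(t)\|_{H^{s-c\epsilon^2}}:\ t\ge0,\ \|u(0)\|_{H^s}\le\epsilon\}=\infty .
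$$

*(b) The low-frequency hypothesis in Theorem 2 cannot be omitted. On $\mathbb R^{1+3}$, with $\Box=\partial_t^2-\Delta$, the system*

$$
\Box\phi=0,\qquad \Box\psi=\phi\,(\partial_t\psi-\partial_1\psi)^2
$$

*blows up in finite time for some arbitrarily small data in $H^{s+1}\times H^s$, for every $s>5/2$.*

Theorems 2 and 4(b) settle the question in [GLY]. The answer is yes for nonlinearities depending only on derivatives, and no in general.

The conjecture is stated informally, and (1), (D), (P) are our precise version of it. We do not reach the low regularities that [IT, IPT1, IPT2] obtain for their particular equations.

### 1.3. The idea

Near the forbidden endpoint, the $L^p_tL^q_x$ Strichartz constant is $O(\sqrt q)$. In the energy estimate at frequency $2^k$ we use the exponent $q\approx k$. Hölder's inequality then places the high-frequency factor in $L^r$ with $r-2\approx1/k$. Interpolating back to $L^2$ costs only $2^{O(k/q)}=O(1)$. Gronwall's inequality gives growth by at most $e^{C\epsilon^2k}$ over all time, which is a loss of $O(\epsilon^2)$ derivatives.

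This is related in spirit to Yudovich's argument and to the losing estimates for log-Lipschitz transport [BC]. It requires no transversality between interacting waves, which is why it applies to the wave equation.

For $m>1$, transversality is available. There we combine a similar interpolation with the planar interaction Morawetz functional of [IPT1, §7.2]; see also [PV].

## 2. Preliminaries

Let $u_k=P_ku$, $k\ge0$, be an inhomogeneous Littlewood–Paley decomposition, and write $\|\cdot\|_q$ for the $L^q_x$ norm. Given $q$, define $p$ and $r$ by

$$
\frac1p=\frac12-\frac1q\quad(q\ge4),\qquad \frac1r=\frac12-\frac2q\quad(q\ge6).
$$

Implicit constants never depend on $k,q,T,\epsilon$, or on the bootstrap constant $K$ below. By time reversal it suffices to consider $t\ge0$.

Put $\mathcal K_k(x)=2^{kd}\langle2^kx\rangle^{-L}$, with $L$ as large as needed. A multiplier $\sigma\in S^l$ acts on $f_k$ by convolution with a kernel $\mathsf k=O(2^{kl}\mathcal K_k)$. We have

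$$
|[\mathsf k*,b]f(x)|\le\int_0^1\!\!\int|h|\,|\mathsf k(h)|\,|\nabla b(x-\tau h)|\,|f(x-h)|\,dh\,d\tau.\tag{4}
$$

If $\sigma$ is Hermitian and $b$ is a real scalar, then

$$
2i\operatorname{Im}\langle b\,\sigma(D)f_k,f_k\rangle=\langle[b,\mathsf k*]f_k,f_k\rangle.\tag{5}
$$

**Lemma 5.** *Assume (D). For $4\le q<\infty$,*

$$
\|u_k\|_{L^pL^q}\lesssim\sqrt q\,2^{\kappa k}\big(\|u_k(0)\|_2+\|(i\partial_t-\Lambda)u_k\|_{L^1L^2}\big),\tag{6}
$$

$$
\|u_k\|_{L^pL^q}\lesssim\sqrt q\,2^{(\kappa+\frac12)k}\big(\|u_k\|_{L^\infty L^2}+2^{-k}\|(i\partial_t-\Lambda)u_k\|_{L^1L^2}\big).\tag{7}
$$

*Proof.* Interpolating (D) with the $L^2$ bound gives

$$
\|e^{-it\Lambda}P_{\le k+1}^2\|_{L^{q'}\to L^q}\lesssim4^{\kappa k}|t|^{-2/p}.
$$

By the sharp Hardy–Littlewood–Sobolev inequality [Lie], convolution with $|t|^{-2/p}$ maps $L^{p'}(\mathbb R)$ to $L^p(\mathbb R)$ with norm

$$
\pi^{2/p-1/2}\,\Gamma(1/q)/\Gamma(1-1/p)\lesssim q .
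$$

The $TT^*$ argument and Duhamel's formula give (6).

For (7), divide time into $2^k$ intervals carrying equal shares of the $L^1L^2$ norm of the source, as in [Ta]. Apply (6) on each interval and sum in $\ell^p$, using $2^{k/p}\le2^{k/2}$. ∎

In Sections 6 and 8 we use the weight

$$
W=\mathcal W[w]:=\big(\langle x\rangle^{-d-1}*|w|^2\big)^{1/2}.
$$

It is subadditive in $w$, and it is positive unless $w=0$. The inequalities of Peetre, Young and Hölder give three further properties.

* **(W1)** $W(x)\lesssim\langle x-y\rangle^{d+1}W(y)$. Hence $\mathcal K_k*W^2\lesssim W^2$, and $\|W^l(\mathcal K_k*f)\|_2\lesssim\|W^lf\|_2$ for $|l|\le2$.
* **(W2)** $\|W\|_q+\|W\|_\infty\lesssim\|w\|_q$ for $2\le q\le\infty$.
* **(W3)** $|\mathsf k*w|\lesssim W$ whenever $|\mathsf k|\lesssim\langle x\rangle^{-d-1}$. This applies to multipliers in $S^{-d-1}$.

## 3. A Gronwall lemma with small derivative loss

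Let $q_k$ be the least power of $2$ with $q_k\ge\max(8,k+1)$, and let $r_k$ be the corresponding exponent $r$.

**Lemma 6.** *Given $s\ge0$ and $C_0\ge1$, there is $C_1=C_1(s,C_0)$ with the following property. Let $K\ge1$ and suppose $\delta:=C_1K^3\epsilon^2\le\frac12$. Let $c_0\ge1$ and $c_j\le2^{|j-k|/2}c_k$ for all $j,k$. Let $u\in C([0,T];H^s)$, and let functions $B_q(t)\ge0$ satisfy*

$$
\|B_q\|_{L^p(0,T)}\le K\epsilon\sqrt q\quad(6\le q<\infty),\qquad \sup_k\|u_k(t)\|_6\le C_0B_6(t).
$$

*Put*

$$
y_k=\epsilon^{-1}2^{ks}\|u_k\|_2,\qquad h_k=\epsilon^{-1}2^{ks}B_{q_k}^2\|u_k\|_{r_k},
$$

*and assume*

$$
y_k(t)\le C_0c_k+\sum_j4^{-|j-k|}\Big(\frac1{12}y_j(t)+C_0\int_0^th_j\Big).\tag{8}
$$

*Then*

$$
\sup_{[0,T]}y_k+\int_0^Th_k\le C_1c_k2^{\delta k}.\tag{9}
$$

*Proof.* **Step 1: time weights.** For dyadic $q\ge8$, set $\alpha_q=B_q^2(B_6/\epsilon)^{6/q}$ and $\eta=3K^3\epsilon^2$. Since $2/p+2/q=1$, Hölder's inequality gives

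$$
\int_0^T\alpha_q\le\|B_q\|_{L^p}^2\big(\|B_6\|_{L^3}/\epsilon\big)^{6/q}\le\eta q.
$$

Define

$$
A_k(t)=\sum_{q=8,16,\dots}\min\Big(1,\frac{k+1}q\Big)^2\int_0^t\alpha_q .
$$

Then $A_0\le\eta$ and

$$
0\le A_k-A_{k-1}\le\sum_{q>k,\ q\text{ dyadic}}\frac{2k+1}{q^2}\,\eta q\le4\eta.\tag{10}
$$

Since $k+1\le q_k\le8(k+1)$, we also have $\alpha_{q_k}\le64A_k'$.

**Step 2: interpolation.** Let $\theta=6/q_k$. Then $\|u_k\|_{r_k}\le\|u_k\|_2^{1-\theta}\|u_k\|_6^\theta$, so

$$
h_k\le\alpha_{q_k}(C_02^{ks})^\theta y_k^{1-\theta}\le\alpha_{q_k}\big(C_02^{ks}/c_k\big)^\theta\max(c_k,y_k).
$$

Now $c_k\ge2^{-k/2}$ and $k\theta\le6$. Therefore

$$
h_k\le C_2A_k'\max(c_k,y_k),\qquad C_2=64\,C_02^{6s+3}.\tag{11}
$$

**Step 3: absorption.** Let $M=12C_0C_2$, and take $C_1$ large enough that $4M\eta\le\delta\log2$. By (10), the weights $g_k(t)=c_ke^{MA_k(t)}$ satisfy

$$
g_j\le2^{|j-k|}g_k,\qquad \sum_j4^{-|j-k|}g_j\le3g_k,\qquad g_k\le2c_k2^{\delta k}.
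$$

We may assume $\inf c_k>0$, by replacing $c_k$ with $c_k+\nu$ and letting $\nu\downarrow0$ at the end. Then

$$
Y=\sup_{k,t}\frac{\max(c_k,y_k(t))}{g_k(t)}
$$

is finite. By (11),

$$
\int_0^th_j\le C_2Yc_j\int_0^tA_j'e^{MA_j}\le\frac{C_2}M\,Yg_j(t).
$$

Inserting this in (8) gives $Y\le C_0+\frac14Y+\frac14Y$. Thus $Y\le2C_0$, and (9) follows. ∎

**How the lemma is applied.** We always take Tao's frequency envelope

$$
c_k=2^{-k/2}+\sum_j2^{-|j-k|/2}y_j(0),\qquad \sum_k c_k^2\lesssim1.
$$

In each application $B_q(t)$, $4\le q\le\infty$, is a norm of the solution, bounded by its Sobolev norm uniformly in $q$. Hence

$$
X(T)=\|B_\infty\|_{L^\infty(0,T)}+\sup_{4\le q<\infty}q^{-1/2}\|B_q\|_{L^p(0,T)}
$$

is continuous in $T$, and $X(0)\lesssim\epsilon$. We will show that for $\epsilon\le\epsilon_0(K)$,

$$
X(T)\le K\epsilon\quad\Longrightarrow\quad X(T)\le C_*\epsilon,\tag{12}
$$

with $C_*$ independent of $K$ and $T$. Fixing a large $K>C_*$, we conclude by continuity that $X\le C_*\epsilon$ and (9) hold throughout the interval of existence.

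## 4. First-order nonlinearities

**Lemma 7.** *Let $z,u\in H^s$ with $s>\frac d2+1$ and $\|z\|_\infty\lesssim1$. Let $\sigma\in S^1$, and let $a=O(|z|^2)$ and $F=O(|z|^3)$ be smooth. For any choice of exponents $q_j\in[6,\infty]$, put*

$$
B_q=\sum_j2^j(\|z_j\|_q+\|u_j\|_q),\qquad H_j=B_{q_j}^2(\|z_j\|_{r_j}+\|u_j\|_{r_j}).
$$

*Then*

$$
2^{ks}\Big(\|[P_k,a(z)]\sigma(D)u\|_2+\|P_kF(z)\|_2\Big)\lesssim\sum_j4^{-|j-k|}2^{js}H_j.
$$

*Proof.* Fix an integer $L\ge s+2$. Since $s\ge2$, it suffices to bound the two norms by $\sum_j2^{-L(k-j)_+}H_j$.

Put $f=\sigma(D)u$ and $a^{(j)}=a(z_{\le j})$. Meyer's telescoping decomposition gives

$$
F(z)=\sum_jm_jz_j,\qquad a(z)f=\sum_ja^{(j)}f_j+\sum_jm_j'z_j,
$$

where the real-linear maps $m_j,m_j'$ are

$$
m_j=\int_0^1F'(\zeta)\,d\tau,\qquad m_j'=f_{<j}\int_0^1a'(\zeta)\,d\tau,\qquad \zeta=z_{<j}+\tau z_j.
$$

By Bernstein's inequality,

$$
\|\partial^\alpha\zeta\|_\infty\lesssim2^{j|\alpha|},\qquad\|\partial^\alpha\zeta\|_q\lesssim2^{j(|\alpha|-1)_+}B_q,\qquad\|\partial^\alpha f_{<j}\|_q\lesssim2^{j|\alpha|}B_q.
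$$

Counting the order of vanishing at zero, each term in the chain rule has at least two small factors. Estimating two of them in $L^q$ gives

$$
\|\partial^\alpha(m_j,m_j')\|_{q/2}\lesssim2^{j|\alpha|}B_q^2,\qquad\|\partial^\alpha\nabla a^{(j)}\|_{q/2}\lesssim2^{j|\alpha|}B_q^2.\tag{13}
$$

We estimate the $j$-th term using $q=q_j$.

By Hölder's inequality, $m_jz_j$ and $m_j'z_j$ are $O(H_j)$ in $L^2$. If $j<k-3$, only frequencies $\sim2^k$ of the coefficient contribute to $P_k$, and (13) gains the factor $2^{-L(k-j)}$.

Consider $P_k(a^{(j)}f_j)$ with $|j-k|>3$. Only frequencies $\sim2^{\max(j,k)}$ of $a^{(j)}$ contribute. Since $\|f_j\|_r\lesssim2^j\|u_j\|_r$, (13) again gives $2^{-L(k-j)_+}H_j$.

For $|j-k|\le3$, write

$$
P_k(a^{(j)}f_j)-a(z)P_kf_j=[P_k,a^{(j)}]f_j+(a^{(j)}-a(z))P_kf_j.
$$

The first term is $O(H_j)$ by (4) and (13). So is the second, because $\|a^{(j)}-a(z)\|_{q/2}\lesssim2^{-j}B_q^2$. ∎

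**A priori bounds for Theorem 1(a).** Let $u\in C([0,T];H^s)$ solve (1). Take $z=Ju$ and $B_q$ as in Lemma 7, and assume $X(T)\le K\epsilon\le1$.

Apply $P_k$ to (1) and pair with $u_k$. The operator $\Lambda$ drops out. By (4) and (5),

$$
|\operatorname{Im}\langle a_\ell(z)\sigma_\ell(D)u_k,u_k\rangle|\lesssim B_q^2\|u_k\|_r\|u_k\|_2.
$$

Since $\|z_j\|_r\lesssim\|u_j\|_r$, Lemma 7 yields

$$
y_k'\lesssim\sum_j4^{-|j-k|}h_j,\qquad \epsilon^{-1}2^{k(s-1)}\|P_kN(u)\|_2\lesssim\sum_j4^{-|j-k|}h_j.\tag{14}
$$

The first inequality implies (8), with $C_0$ independent of $K$. Lemma 6 and the second inequality give

$$
\|u_k\|_{L^\infty L^2}+2^{-k}\|P_kN(u)\|_{L^1L^2}\lesssim\epsilon c_k2^{-k(s-\delta)}.\tag{15}
$$

By (7),

$$
\|u_k\|_{L^pL^q}\lesssim\sqrt q\,\epsilon\,2^{-k(s-\delta-\kappa-\frac12)}.\tag{16}
$$

Take $\epsilon$ so small that $2\delta<s-\max(\frac d2+1,\kappa+\frac32)$. We can then sum (16), and sum (15) using Bernstein's inequality, to get $X(T)\lesssim\epsilon$. This proves (12).

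It remains to bound the $H^s$ norm. For $q\ge q_*$, with $q_*$ fixed and large, (16) and Bernstein's inequality give $\|B_\infty\|_{L^p}\lesssim\sqrt q\,\epsilon$. Choosing $q=q_*+\log\langle t\rangle$, we find

$$
\int_0^tB_\infty^2\lesssim t^{2/q}q\epsilon^2\lesssim\epsilon^2(1+\log\langle t\rangle).
$$

With every $q_j=\infty$, the proof of (14) gives $y_k'\lesssim B_\infty^2\sum_j4^{-|j-k|}y_j$. Gronwall's inequality in $\ell^2$ now yields

$$
\sum_k4^{ks}\sup_{[0,t]}\|u_k\|_2^2\lesssim\epsilon^2\langle t\rangle^{C\epsilon^2}.\tag{17}
$$

Solutions are constructed in Section 7.

## 5. Wave systems: proof of Theorem 2

By the classical local theory [HKM], for $s>5/2$ there is a unique local solution in $H^{s+1}\times H^s$. It continues while this norm stays bounded and $(\phi,\partial\phi)$ stays small in $L^\infty$. So we need only a priori bounds.

Let $u=(u^0,\dots,u^3)=\partial\phi$. Set $z=u$ if $Q$ and $F$ are independent of $\phi$, and $z=(\phi,u)$ otherwise. Define $B_q$ as in Lemma 7 and assume $X(T)\le K\epsilon$.

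**Energy estimate.** Put $G^{00}=I-Q^{00}$ and $G^{jl}=\operatorname{diag}(\mathsf c_I^2)\delta^{jl}+Q^{jl}$. With summation over repeated indices, (3) gives

$$
G^{00}\partial_tu^0=2Q^{0j}\partial_ju^0+G^{jl}\partial_ju^l+F,\qquad G^{lj}\partial_tu^j=G^{lj}\partial_ju^0.
$$

This has the form $A(z)\partial_tu=A^j(z)\partial_ju+(F,0)$. The matrices are symmetric and constant up to $O(|z|^2)$, and $A$ is uniformly positive. Multiplying by $A^{-1}$ and applying $P_k$ gives

$$
\partial_tu_k=A^{-1}A^j\partial_ju_k+R_k,
$$

where $R_k$ obeys the bound in Lemma 7. Therefore

$$
\frac d{dt}\langle Au_k,u_k\rangle=\langle(\partial_tA-\partial_jA^j)u_k,u_k\rangle+2\langle AR_k,u_k\rangle .
$$

The equation gives $|\partial_tz|\lesssim|z|+|\nabla z|$, so $\|\partial_tA-\partial_jA^j\|_{q/2}\lesssim B_q^2$.

For $j\ge1$ we have $\|z_j\|_r\lesssim\|u_j\|_r$. For the term $j=0$ in Lemma 7, use the exponent $6$ instead. Its contribution to (8) is

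$$
\lesssim\epsilon^{-1}4^{-k}\int B_6^3\lesssim4^{-k}K^3\epsilon^2\lesssim c_k.
$$

Thus (8) holds. As before we obtain (15), with $N(u)$ replaced by the right side $\mathcal G$ of (3). Since $\|P_0\phi\|_\infty\lesssim\|\nabla\phi\|_2$, this gives $B_\infty\lesssim\epsilon$.

**High frequencies.** For $k\ge1$, apply (7) with $\kappa=1$ to $(\partial_t-i\mathsf c_I|D|)\phi^I_k$. This gives (16) for $z_k$. The contribution to $X$ is $O(\epsilon)$ because $s>5/2$.

**Low frequencies.** We have

$$
\big\||D|^{-1/2}e^{\pm it|D|}P_0f\big\|_{L^pL^q}\lesssim\sqrt q\,\|f\|_2,\qquad 4\le q<\infty.\tag{18}
$$

For $q=4$ this is Strichartz's classical estimate, which holds without $P_0$. For $q\ge6$, rescaling (6) gives the constant $\sqrt q\,\mu^{2/p-1/2}\le\sqrt q\,\mu^{1/6}$ at dyadic frequency $\mu\le2$, up to an absolute factor. This is summable in $\mu$. Interpolation covers $4<q<6$.

Compose (18) with the dual of the $L^4$ estimate and apply the Christ–Kiselev lemma [CK]. Its constant is uniform because $p\ge2>4/3$. Using the hypotheses on the data,

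$$
\|z_0\|_{L^pL^q}\lesssim\sqrt q\big(\epsilon+\|\mathcal G\|_{L^{4/3}_{t,x}}\big)\lesssim\sqrt q\big(\epsilon+\|B_4\|_{L^4}^3\big)\lesssim\sqrt q\,\epsilon.
$$

This proves (12).

The proof of (17) is unchanged, with the term $j=0$ treated as above. Also $\|\phi(t)\|_2\lesssim\epsilon\langle t\rangle$. Hence the solution is global.

By (15), $\mathcal G\in L^1L^2$, so $\partial\phi$ scatters in $L^2$. The square-summable bound on $u_k$ in (15) upgrades the convergence to $H^{s-\delta}$. ∎

## 6. Nonlinearities of higher order

Assume $m>1$ and (P), and put $n_0=\lceil m\rceil+1$. The operators $\Lambda$ and $\sigma_\ell$ act componentwise on tuples of $\mathbb C^n$-valued functions.

### 6.1. A linear estimate

Fix $C_0$, and suppose that on $[0,T]$

$$
\|w\|_{L^\infty L^2}+\|(i\partial_t-\Lambda)w\|_{L^1L^2}\le C_0.\tag{19}
$$

Let $W=\mathcal W[w]$. Consider

$$
i\partial_tv=\Lambda v+\sum_\ell a_\ell\,\sigma_\ell(D)v+\sum_i\Big(b_i\,\pi_i(D)v+b_i'\,\overline{\pi_i(D)v}\Big).\tag{20}
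$$

Here the sums are finite, $\pi_i\in S^{m-1}$, the $a_\ell$ are real scalars, and the $b_i,b_i'$ are matrices. We assume

$$
|\partial_x^\alpha(a_\ell,b_i,b_i')|\le\eta W^2,\qquad|\alpha|\le n_0.\tag{21}
$$

**Lemma 8.** *There are $k_0$ and $\eta_0>0$, independent of $T$ and $w$, such that for $\eta\le\eta_0$ every solution $v\in C([0,T];H^m)$ of (20) satisfies*

$$
\sum_k\|v_k\|_{L^\infty L^2}^2\lesssim\|v(0)\|_2^2+\sum_k2^{k(m-1)}\|W^{\rm hi}_kv_k\|_{L^2_{t,x}}^2.\tag{22}
$$

*Here $W_k^{\rm hi}=\mathcal W[w_{>k/2}]$ for $k\ge k_0$, and $W_k^{\rm hi}=W$ for $k<k_0$.*

*Proof.* Set

$$
\lambda_k=2^{k(m-1)},\qquad\mathcal S_k=\lambda_k^{1/2}\|Wv_k\|_{L^2_{t,x}},\qquad\tilde{\mathcal S}_k=\sum_j2^{-|j-k|}\mathcal S_j.
$$

Since $W\lesssim1$ and $v\in C([0,T];H^m)$, the sum $\sum\mathcal S_k^2$ is finite.

**Step 1: localization.** Let $z$ be a scalar component of $\chi(D)v$. Here $\chi$ is the symbol of $P_k$, possibly multiplied by a bump function adapted to a ball of radius $\beta2^k$. The small constant $\beta$ is fixed in Step 3. Then

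$$
i\partial_tz=\omega(D)z+\sum_\ell a_\ell\sigma_\ell(D)z+f,\qquad\|W^{-1}f\|_{L^2_{t,x}}\lesssim_\beta\eta\lambda_k^{1/2}\tilde{\mathcal S}_k.
$$

To check the bound, note that $f$ consists of the commutators $[\chi(D),a_\ell]\sigma_\ell v$ and the localized lower-order terms. For $|j-k|\le3$, (4), (21) and (W1) bound the contribution of $v_j$ by $\eta\lambda_k\|Wv_j\|_{L^2_{t,x}}$.

For $|j-k|>3$, only frequencies $\sim2^{\max(j,k)}$ of the coefficients contribute. These parts are $O(\eta2^{-n_0\max(j,k)}W^2)$ pointwise. Since $n_0\ge m+1$, the contribution is $O(\eta2^{-|j-k|}\mathcal S_j)$.

In particular, $\iint|f||z|\lesssim_\beta\eta\tilde{\mathcal S}_k^2$.

**Step 2: energy.** For real $b$, (4) and (5) give

$$
|\operatorname{Im}\langle b\,\sigma_\ell(D)z,z\rangle|\lesssim\lambda_k\int_{-1}^1\!\iint\mathcal K_k(h)\,|\nabla b(x+\tau h)|\,|z(x)|^2\,dx\,dh\,d\tau.\tag{23}
$$

Taking $b=a_\ell$ and using (W1), we obtain

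$$
\|v_k\|_{L^\infty L^2}^2\lesssim D_k:=\|v_k(0)\|_2^2+\eta\tilde{\mathcal S}_k^2.\tag{24}
$$

**Step 3: the Morawetz estimate.** Let $k\ge k_0$, and let $z$ be localized to a ball with center $\xi_0$. Rotate coordinates so that $\nabla\omega(\xi_0)=\gamma e_1$, where $\gamma\gtrsim\lambda_k$. Write $x=(x_1,x')$ and

$$
\rho_z=\int|z|^2dx',\qquad\rho_w=\int|w_{\le k/2}|^2dx'.
$$

We first compute the linear fluxes. Suppose that $\nabla\omega(\xi)=\mathbf c+\int\mathbf k(h)e^{ih\cdot\xi}dh$ on a convex set containing the Fourier support of $z$. The identity

$$
\omega(\xi)-\omega(\zeta)=(\xi-\zeta)\cdot\int_0^1\nabla\omega(\tau\xi+(1-\tau)\zeta)\,d\tau
$$

gives $2\operatorname{Im}(\bar z\,\omega(D)z)=-\operatorname{div}\mathbf j$, with

$$
\mathbf j=\mathbf c|z|^2+\int_0^1\!\!\int\mathbf k(h)\,z(x+\tau h)\,\overline{z(x-(1-\tau)h)}\,dh\,d\tau.
$$

For $z$ we may take $\mathbf c=\gamma e_1$ and $\|\mathbf k\|_1\le C\beta\lambda_k$, with $C$ independent of $\beta$. For each component of $w_{\le k/2}$, (P) allows $\mathbf c=0$ and $\|\mathbf k\|_1\le C\lambda_k^{1/2}$.

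Integrate in $x'$ and use the Cauchy–Schwarz inequality. The fluxes $j_z,j_w$ of $\rho_z,\rho_w$ then satisfy

$$
|j_z-\gamma\rho_z|\le\nu_z*\rho_z,\qquad|j_w|\le\nu_w*\rho_w,\tag{25}
$$

for positive measures of masses at most $C\beta\lambda_k$ and $C\lambda_k^{1/2}$.

For $y\in\mathbb R$ define

$$
\Phi_y(t,x_1)=\int_{-\infty}^{x_1-y}\rho_w,\qquad I_y(t)=\int\Phi_y|z|^2dx,
$$

$$
Y=\sup_y\int_0^T\!\!\int\rho_w(t,x_1-y)\,\rho_z(t,x_1)\,dx_1dt.
$$

Bernstein's inequality shows that $Y<\infty$. Also $0\le\Phi_y\lesssim1$, so $0\le I_y\lesssim D_k$. Differentiating,

$$
\begin{aligned}
I_y'={}&\int\big(\rho_w(x_1-y)j_z(x_1)-j_w(x_1-y)\rho_z(x_1)\big)dx_1\\
&+2\operatorname{Im}\Big\langle\Phi_y\Big(\sum_\ell a_\ell\sigma_\ell z+f\Big),z\Big\rangle+O\big(\|(i\partial_t-\Lambda)w\|_2\|z\|_2^2\big).
\end{aligned}
$$

Apply (23) with $b=\Phi_ya_\ell$, for which $|\nabla b|\lesssim\eta W^2+\eta\rho_w(x_1-y)$. Integrate in time, use (19), (24), (25) and Step 1, and take the supremum in $y$. The result is

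$$
\gamma Y\le C\big(\beta+\lambda_k^{-1/2}+\eta\big)\lambda_kY+C_\beta D_k .
$$

Choose $\beta$ small, $k_0$ large and $\eta$ small. Then $\lambda_kY\lesssim D_k$.

**Step 4: summation.** Since

$$
\mathcal W[w_{\le k/2}]^2(x)\le\int\langle y\rangle^{-d-1}\rho_w(x_1-y)\,dy,
$$

we have $\|\mathcal W[w_{\le k/2}]z\|_{L^2_{t,x}}^2\lesssim Y$. Sum over the components and over the $O(1)$ balls covering the frequency annulus. This gives

$$
\mathcal S_k^2\lesssim D_k+\lambda_k\|W_k^{\rm hi}v_k\|_{L^2_{t,x}}^2 ,
$$

which is trivially true also for $k<k_0$. Sum in $k$ and absorb $\eta\sum\tilde{\mathcal S}_k^2\lesssim\eta\sum\mathcal S_k^2$. Together with (24), this proves (22). ∎

### 6.2. A priori bounds for Theorem 1(b)

Let $u$ be a solution on $[0,T]$ that lies in every Sobolev space. Make the bootstrap assumption

$$
\|N(u)\|_{L^1H^{s-n_0}}\le\epsilon.\tag{26}
$$

Then $\|u\|_{L^\infty H^{s-n_0}}\le2\epsilon$, and (6) gives

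$$
\|u_k\|_{L^pL^q}\lesssim\sqrt q\,\epsilon\,2^{-k(s-n_0-\kappa)}.\tag{27}
$$

Put $s_1=s/2+2n_0+d+1$ and $w=\epsilon^{-1}\langle D\rangle^{s_1}u$. For large $s$, (19) holds. Let $Z=(Ju,(\sigma_\ell u)_\ell)$. By (W3),

$$
|\partial^\gamma Z|\lesssim\epsilon W\lesssim\epsilon,\qquad|\gamma|\le s/2+n_0.\tag{28}
$$

We claim that $v=(\partial^\alpha u)_{|\alpha|\le s}$ solves a system of the form (20). The nonlinearity $N(u)$ is a smooth function of $Z$ vanishing to third order. In each term of $\partial^\alpha N(u)$, single out a factor $\partial^\gamma Z$ with the most derivatives. Its coefficient is a smooth function of at most $s/2$ derivatives of $Z$, vanishing to second order. By (28), this coefficient satisfies (21) with $\eta\lesssim\epsilon^2$.

The factors $\sigma_\ell\partial^\alpha u$ give the principal terms in (20). Every other singled-out factor is $\partial^\gamma Ju$ with $|\gamma|\le s$, or $\sigma_\ell\partial^\gamma u$ with $|\gamma|<s$, up to conjugation. Each of these is a multiplier of order $m-1$ applied to $v$. This proves the claim.

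By (W2) and (27),

$$
\|W_k^{\rm hi}v_k\|_{L^2_{t,x}}\le\|W_k^{\rm hi}\|_{L^4_{t,x}}\|v_k\|_{L^4_{t,x}}\lesssim\epsilon\,2^{-\frac k2(s-s_1-n_0-\kappa)}2^{k(n_0+\kappa)}.
$$

For large $s$, the last sum in (22) is therefore $O(\epsilon^2)$. Hence

$$
\sum_k4^{ks}\|u_k\|_{L^\infty L^2}^2\lesssim\epsilon^2.\tag{29}
$$

Finally fix $q=12s$. Interpolating (29) with $\|u_k\|_{L^3L^6}\lesssim\epsilon$ gives

$$
\|u_k\|_{L^{q/2}L^r}\lesssim\epsilon2^{-ks(1-6/q)}=\epsilon2^{-k(s-1/2)}.
$$

For $|\alpha|\le s-n_0$, the expansion above gives $|\partial^\alpha N(u)|\lesssim\epsilon^2W^2\sum_{|\gamma|\le s-n_0}|\partial^\gamma Z|$. Since $s-n_0+m\le s-1$,

$$
\|N(u)\|_{L^1H^{s-n_0}}\lesssim\epsilon^2\|W\|_{L^pL^q}^2\sum_k2^{k(s-1)}\|u_k\|_{L^{q/2}L^r}\lesssim\epsilon^3.
$$

This improves (26). By continuity, (26) and (29) hold throughout the interval of existence.

## 7. Completion of the proof of Theorem 1

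**Existence.** Replace the data by $P_{\le R}u(0)$, and replace $J,\sigma_\ell$ by $JP_{\le R},\sigma_\ell P_{\le R}$. The new equation has the form (1), with symbol bounds uniform in $R$. Its nonlinearity $N^R$ is locally Lipschitz from $L^2$ to every Sobolev space. Picard iteration and the a priori bounds give global smooth solutions $u^R$.

The functions $e^{it\Lambda}u^R$ are locally bounded in $H^s$ and equicontinuous in $L^2$. Along a subsequence, $u^R(t)\rightharpoonup u(t)$ in $H^s$ for every $t$. Since $s-m>d/2$, the functions $JP_{\le R}u^R(t)$ and $\sigma_\ell P_{\le R}u^R(t)$ converge locally uniformly in $x$. Thus $N^R(u^R(t))\rightharpoonup N(u(t))$ in $L^2$, and $u$ satisfies Duhamel's formula.

By lower semicontinuity, $N(u)\in L^1L^2$ and

$$
\sum_k4^{k(s-\delta)}\|u_k\|_{L^\infty L^2}^2\lesssim\epsilon^2,\tag{30}
$$

where $\delta=C\epsilon^2$ in case (a) and $\delta=0$ in case (b). In case (a), (17) also passes to the limit. These bounds imply $u\in C_tH^s$ and the estimates in the theorem.

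**Scattering.** Since $N(u)\in L^1L^2$, the function $e^{it\Lambda}u(t)$ converges in $L^2$. By (30), it converges in $H^{s-\delta}$.

**Uniqueness.** Let $u'\in C_tH^s$ be another solution, agreeing with $u$ at some time, and put $v=u-u'$.

For $m=1$, use the classical Calderón commutator bound $\|[\sigma(D),a]\|_{L^2\to L^2}\lesssim\|a\|_{W^{1,\infty}}$ for $\sigma\in S^1$. It gives $\frac d{dt}\|v\|_2^2\lesssim\|v\|_2^2$ locally in time, so $v=0$.

For $m>1$, take $w=\epsilon^{-1}\langle D\rangle^{s_1}(u,u')$. On a sufficiently short interval of length $T$, (19) holds and $v$ solves (20) with $\eta\lesssim\epsilon^2$. Moreover $\|W_k^{\rm hi}\|_\infty\lesssim2^{-k(s-s_1)/2}$. The right side of (22) is then at most $CT$ times the left side, so $v=0$ for small $T$. ∎

## 8. Klein–Gordon: proof of Theorem 3

We obtain (8) by a normal form argument [Sh], after diagonalizing the principal part in the spirit of [AD].

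Dividing by the coefficient of $\phi_{tt}$, we may assume

$$
G=2h^j\partial_j\phi_t+h^{jl}\partial_j\partial_l\phi+f,
$$

where $h$ and $f$ are smooth functions of $(\phi,\partial\phi)$ vanishing to first and second order. Then $(\partial_t+i\langle D\rangle)u=G$. The classical local solution persists while $Z=(\phi,\partial\phi,\nabla\partial\phi)$ stays small in $L^\infty$.

Set

$$
B_q=\|\langle D\rangle^{s-5}u\|_q,\qquad W=\mathcal W[\langle D\rangle^{s-5}u].
$$

Assume $X(T)\le K\epsilon$, so that $W\lesssim K\epsilon\ll1$.

Let $\psi=(\partial_x^\alpha\phi)_{|\alpha|\le s}$ and $v=\psi_t-i\langle D\rangle\psi=(\partial_x^\alpha u)_{|\alpha|\le s}$, and write $\mathbf v=(v,\bar v)$. Expanding as in §6.2 gives

$$
\psi_{tt}-2h^j\partial_j\psi_t+(1-\Delta-h^{jl}\partial_j\partial_l)\psi=b(Y)(\psi,\partial\psi).\tag{31}
$$

Here $Y=(\partial_x^\gamma Z)_{|\gamma|\le s/2}$, and $b$ is a smooth matrix with $b(0)=0$.

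### 8.1. Operator classes

We use Weyl quantization. The weights $\mu(\xi)$ are products of powers of $\langle\xi\rangle$ and of

$$
m_k(\xi)=\big(2^{-k}\langle\xi\rangle+2^k\langle\xi\rangle^{-1}\big)^{-2}.
$$

The symbol of $P_k$ has weight $m_k$, uniformly in $k$, and $m_k\approx4^{-|j-k|}$ where $\langle\xi\rangle\approx2^j$. We define three classes of operators.

* $\Sigma_n(\mu)$ consists of the operators whose symbols satisfy $|\partial_x^\alpha\partial_\xi^\beta a|\lesssim W^n\mu\langle\xi\rangle^{-|\beta|}$.
* $\mathcal L(\mu)$ consists of those with symbol $\ell_+(D_x,\xi)u+\ell_-(D_x,\xi)\bar u$, where $\ell_\pm$ are independent of $t$ and $u$, and
$$|\partial_\zeta^\alpha\partial_\xi^\beta\ell_\pm(\zeta,\xi)|\lesssim\langle\zeta\rangle^{s/2+C_{\alpha\beta}}\mu(\xi)\langle\xi\rangle^{-|\beta|},$$
with exponents $C_{\alpha\beta}$ independent of $s$.
* $\mathcal A(\mu)=\mathcal L(\mu)+\Sigma_2(\mu)$.

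By (W1), $W^n\mu$ is an admissible weight for the metric $|dx|^2+\langle\xi\rangle^{-2}|d\xi|^2$, with uniform constants. The Weyl calculus [Hö, Theorem 18.5.4] says that if $a^w\in\Sigma_n(\mu)$ and $b^w\in\Sigma_{n'}(\mu')$, then

$$
a^wb^w-(ab)^w\in\Sigma_{n+n'}(\mu\mu'\langle\xi\rangle^{-1}).\tag{32}
$$

Each seminorm of the remainder is controlled by finitely many seminorms of $a$ and $b$.

We use (32) a fixed number of times, with weights whose admissibility constants do not depend on $s$. It therefore suffices to have the $\Sigma_n$ bounds up to a fixed order independent of $s$. Symbols of finite smoothness are handled by mollifying in $x$, which preserves the bounds by (W1). We take $s$ large compared with that order. Then (W3) gives $\mathcal A(\mu)\subset\Sigma_1(\mu)$.

We need four facts.

**(i) Coefficients.** Suppose $H(Y,\xi)$ is smooth in $Y$ with values in $S^l$, and $H(0,\xi)=0$. Then $H^w\in\mathcal A(\langle\xi\rangle^l)$. This follows from Taylor's formula and (W3), because $Y$ is obtained from $u,\bar u$ by multipliers of order $s/2+1$.

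**(ii) Products.** The rule (32) holds with the classes $\mathcal A$ in place of $\Sigma_n$, also when one factor is a Fourier multiplier. Indeed, composing an element of $\mathcal L$ with $g(D)$ on the left or right multiplies $\ell_\pm$ by $g(\xi+\zeta/2)$ or $g(\xi-\zeta/2)$. By Peetre's inequality, these differ from $g(\xi)$ by a symbol of one lower order with polynomial growth in $\zeta$. All other products lie in $\Sigma_2$.

**(iii) Bounds.** If $A\in\Sigma_n(\mu)$ and $n\le2$, then

$$
\|Af_j\|_2\lesssim\mu(2^j)\|W^nf_j\|_2,\qquad|Af_j|\lesssim\mu(2^j)W^n\|f_j\|_\infty.
$$

To see this, compose $A$ with a cutoff to frequency $2^j$. Integration by parts and (W1) bound the resulting kernel by $\mu(2^j)W(x)^n\mathcal K_j(x-y)$.

**(iv) Normal forms.** For $L\in\mathcal L(\mu)$ and $\iota=\pm1$, there is an operator $E$ with

$$
\partial_tE+i\langle D\rangle E-i\iota E\langle D\rangle+L\in\Sigma_2(\mu).\tag{33}
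$$

We have $E\in\mathcal L(\mu)$ if $\iota=1$, and $E\in\mathcal L(\mu\langle\xi\rangle^{-1})$ if $\iota=-1$.

To prove (iv), replace $\ell_\pm$ by $e_\pm=i\ell_\pm/\Omega_\pm$, where

$$
\Omega_\pm=\langle\xi+\zeta/2\rangle-\iota\langle\xi-\zeta/2\rangle\mp\langle\zeta\rangle.
$$

If $\iota=1$, then $|\Omega_\pm|\ge\langle\zeta\rangle-|\zeta|\ge(2\langle\zeta\rangle)^{-1}$. In this case $\Omega_\pm$ is a symbol of order $0$ in $\xi$, with polynomial growth in $\zeta$.

If $\iota=-1$, then $\Omega_\pm$ has order $1$. The sum of its first two terms is at least $\max(2\langle\xi\rangle,\sqrt{4+|\zeta|^2})$, which gives $|\Omega_\pm|\ge\langle\xi\rangle\langle\zeta\rangle^{-2}$.

So $E$ lies in the stated class. The terms linear in $u$ cancel in (33), leaving the symbol $(e_++e_-)(D_x,\xi)G$. This lies in $\Sigma_2(\mu)$ by (W1), since the required $s/2+O(1)$ derivatives of $G$ are $O(W^2)$.

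### 8.2. The energy estimate

Define

$$
V=(h^j\xi_j)^w,\qquad\Gamma=\Big(\sqrt{\langle\xi\rangle^2+h^{jl}\xi_j\xi_l+(h^j\xi_j)^2}\Big)^w,\qquad\mathcal T=\Gamma-V.
$$

These operators have real scalar symbols, so they are symmetric. By (i) and the equation, $V$, $\Gamma-\langle D\rangle$ and their time derivatives lie in $\mathcal A(\langle\xi\rangle)$. We have

$$
(\partial_t+i\mathcal T)(\partial_t-iV-i\Gamma)=\partial_t^2-2iV\partial_t+\Gamma^2-V^2-[V,\Gamma]-i(V_t+\Gamma_t).
$$

By (ii), this differs from the operator on the left of (31) by an element of $\mathcal A(1)\partial_t+\mathcal A(\langle\xi\rangle)$. Hence $w=(\partial_t-iV-i\Gamma)\psi$ satisfies

$$
w-v\in\mathcal A(1)\mathbf v,\qquad(\partial_t+i\mathcal T)w\in\mathcal A(1)\mathbf v.\tag{34}
$$

Put $T_1=\mathcal T-\langle D\rangle$. Since $[T_1,P_k]\in\mathcal A(m_k)$, (34) gives

$$
(\partial_t+i\mathcal T)P_kw\in L_1w+L_2\bar w+\Sigma_2(m_k)\mathbf v,\qquad L_1,L_2\in\mathcal L(m_k).
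$$

Apply (iv) to $L_1$ with $\iota=1$ and to $L_2$ with $\iota=-1$, obtaining $E_1$ and $E_2$. Set

$$
w^{(k)}=P_kw+E_1w+E_2\bar w.
$$

Modulo $\Sigma_2(m_k)\mathbf v$, the expression $(\partial_t+i\mathcal T)w^{(k)}$ equals

$$
i[T_1,E_1]w+E_1(\partial_t+i\mathcal T)w+iT_1E_2\bar w+E_2(\partial_t-i\langle D\rangle)\bar w.
$$

All four terms lie in $\Sigma_2(m_k)\mathbf v$. For the first, the symbol of $T_1$ is scalar, so the commutator gains one order. For the second, use (34). For the last two, use (34) and the extra order gained by $E_2$.

By the symmetry of $\mathcal T$ and (iii),

$$
\frac d{dt}\|w^{(k)}\|_2\lesssim\sum_j4^{-|j-k|}\|W^2v_j\|_2,\qquad\|w^{(k)}-v_k\|_2\lesssim K\epsilon\sum_j4^{-|j-k|}\|v_j\|_2.
$$

In the notation of Lemma 6, $\|v_j\|_2\approx\epsilon y_j$ and $\|W^2v_j\|_2\lesssim\epsilon h_j$. Thus (8) holds when $K\epsilon$ is small, and Lemma 6 gives

$$
\|v_k\|_{L^\infty L^2}+\|W^2v_k\|_{L^1L^2}\lesssim\epsilon c_k2^{\delta k}.\tag{35}
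$$

### 8.3. Closing the bootstrap

By (31), $(\partial_t+i\langle D\rangle)v\in\mathcal A(\langle\xi\rangle)\mathbf v$. Applying (iv) directly, we find $\tilde v\in v+\mathcal L(\langle\xi\rangle)\mathbf v$ with

$$
(\partial_t+i\langle D\rangle)\tilde v\in\Sigma_2(\langle\xi\rangle^2)\mathbf v.
$$

The symbol of $2^{-3k}P_k$ is bounded in $S^{-3}$. Since $\delta\le\frac12$, (iii) and (35) give

$$
\|(\partial_t+i\langle D\rangle)\tilde v_k\|_{L^1L^2}\lesssim2^{3k}\sum_j2^{-j}\|W^2v_j\|_{L^1L^2}\lesssim2^{3k}\epsilon,\tag{36}
$$

$$
|\tilde v_k-v_k|\lesssim2^{3k}W\sum_j4^{-j}\|v_j\|_\infty\lesssim2^{3k}\epsilon W,\qquad\|\tilde v_k-v_k\|_2\lesssim2^{3k}\epsilon\|W\|_\infty.\tag{37}
$$

Now (6), with $\kappa=1$, yields

$$
2^{ks}\|u_k\|_{L^pL^q}\lesssim\|v_k\|_{L^pL^q}\lesssim\sqrt q\,2^{4k}(\epsilon+K\epsilon^2).
$$

Summing in $k$ gives $\|B_q\|_{L^p}\lesssim\sqrt q\,\epsilon$, and (35) gives $B_\infty\lesssim\epsilon$. This proves (12), and with it global existence.

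The function $B_6(t)$ is Lipschitz and belongs to $L^3(0,\infty)$, so it tends to zero. By (W2), so does $\|W(t)\|_\infty$. By (36) and (37), each $e^{it\langle D\rangle}u_k(t)$ converges in $L^2$. Finally, (35) gives convergence of $e^{it\langle D\rangle}u(t)$ in $H^{s-\delta}$. ∎

## 9. Sharpness: proof of Theorem 4

**(a)** On $\mathbb R^{1+2}$ consider

$$
i\varphi_t=(D_1+D_1D_2)\varphi,\qquad i\psi_t=\langle D\rangle\psi+i|\varphi|^2\psi.
$$

For large $T$ let

$$
\Omega=\{\xi\in[0,1]^2:\ \xi_1\xi_2\le1/T\},\qquad|\Omega|=\frac{1+\log T}T.
$$

Take $\hat\varphi(0)=c_s\epsilon|\Omega|^{-1/2}1_\Omega$, with $c_s$ chosen so that $\|\varphi(0)\|_{H^s}\le\epsilon/2$. Then $\varphi(t,y+te_1)$ is a constant multiple of

$$
\epsilon|\Omega|^{-1/2}\int_\Omega e^{i(y\cdot\xi-t\xi_1\xi_2)}d\xi.
$$

For $0\le t\le T$ and $|y|\le\frac14$, the phase has modulus less than $1.4<\pi/2$. Hence $g(t,y)=|\varphi(t,y+te_1)|^2$ satisfies $g\gtrsim\epsilon^2|\Omega|$ there. Everywhere, $|\partial_y^\alpha g|\lesssim\epsilon^2|\Omega|$.

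Put $\lambda=T^2$, and fix a nonzero $\chi\in C_c^\infty(\{|y|<\frac14\})$. Write

$$
\psi=c_s'\,\epsilon\lambda^{-s}e^{i\lambda x_1-it\langle\lambda\rangle}f(t,x-te_1),\qquad f(0)=\chi,
$$

with $c_s'$ chosen so that $\|\psi(0)\|_{H^s}\le\epsilon/2$. Then $f_t=gf-iR(D)f$, where

$$
R(\zeta)=\langle\lambda e_1+\zeta\rangle-\langle\lambda\rangle-\zeta_1=O(\lambda^{-1}\langle\zeta\rangle^2).
$$

The function $f^\circ=\chi\exp\int_0^tg$ satisfies

$$
\sup_{[0,T]}\|f^\circ\|_{H^2}\lesssim T^{C\epsilon^2},\qquad\|f^\circ(T)\|_2\gtrsim T^{c_1\epsilon^2}
$$

for some $c_1>0$. The $L^2$ energy estimate gives $\|(f-f^\circ)(T)\|_2\lesssim\lambda^{-1}T^{1+C\epsilon^2}$, which tends to zero. By the $H^2$ bound, the part of $f^\circ(T)$ at frequencies above $\lambda/2$ also tends to zero. Taking $c=c_1/4$, we conclude that

$$
\|\psi(T)\|_{H^{s-c\epsilon^2}}\gtrsim\epsilon\,T^{(c_1-2c)\epsilon^2}\to\infty.
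$$

**(b)** We use plane waves inside a light cone, following Lindblad [Lin]. Let $\chi_T$ equal $1$ for $|x-Te_1|\le T+1$ and vanish for $|x-Te_1|\ge T+2$, with derivatives bounded uniformly in $T$. Take $\phi(0)=\psi(0)=0$ and

$$
\phi_t(0)=\frac{\epsilon\,\chi_T}{\sqrt{T\log T}\,\langle x_1\rangle},\qquad\psi_t(0)=\frac{\epsilon\,\chi_T}{\sqrt T\,\langle x_1\rangle^2}.
$$

The cross-section of $\operatorname{supp}\chi_T$ at $x_1$ has area $O(T\langle x_1\rangle)$. Hence both functions are $O(\epsilon)$ in $H^s$, uniformly in $T$.

Suppose the solution exists on $[0,T]$. Its $x_2$ and $x_3$ derivatives solve a linear wave system whose data vanish on the ball $|x-Te_1|<T+1$. They therefore vanish in the cone $|x-Te_1|<T+1-t$. This cone contains the ray $x=te_1$, $0\le t\le T$.

Along this ray, $w=(\partial_t-\partial_1)\psi$ satisfies $w'=\phi w^2$ and $w(0)=\epsilon T^{-1/2}$. By d'Alembert's formula,

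$$
\phi(t,te_1)=\frac\epsilon{2\sqrt{T\log T}}\int_0^{2t}\frac{dy}{\langle y\rangle}.
$$

For $w$ to stay finite we need $w(0)\int_0^T\phi\,dt<1$. But this quantity is $\gtrsim\epsilon^2\sqrt{\log T}$, a contradiction for large $T$. ∎
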